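\documentclass[11pt,oneside,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\title{Stability conditions on products of K3 surfaces and curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\P}{\mathcal P}
\newcommand{\Q}{\mathcal Q}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\T}{\mathcal T}
\newcommand{\F}{\mathcal F}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\DD}{\overline{\mathbb D}}
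\newcommand{\Stab}{\operatorname{Stab}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\tensor}{\otimes}
\newcommand{\lra}{\longrightarrow}
\newcommand{\Step}[1]{\smallskip\noindent\textsc{Step #1.}}

\begin{document}

\begin{abstract}
Bridgeland's covering theorem for stability conditions on a K3 surface is extended to the product of a K3 surface with any number of curves of positive genus. The period domain of the product is the space of multi-affine polydiscs in the period domain of the surface.
\end{abstract}

\maketitle

\section{Introduction}

To describe a connected component of a space of stability conditions, one has to know exactly how far the central charge can be deformed. Bridgeland \cite{B2} solved this problem for K3 surfaces: he found a component which covers an explicit period domain, and he identified the deck transformations with autoequivalences. The argument depends on the inequality $v^2\geq -2$ for the Mukai vector of a stable object. In higher dimensions Riemann--Roch and Serre duality give no such inequality, and few complete components are known.

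This paper extends Bridgeland's theorem to the varieties $X\times C_1\times\cdots\times C_n$, where $X$ is a K3 surface and the $C_j$ are curves of positive genus. The statement is Theorem \ref{main} below, and Bridgeland's theorem is its case $n=0$. When the curves are elliptic these varieties have trivial canonical bundle. For the threefold $X\times E$, with $E$ an elliptic curve, every component of the space of numerical stability conditions with the support property is described as a covering space.

\subsection{}
Let $X$ be a complex projective K3 surface and $\D(X)$ its bounded derived category of coherent sheaves. The numerical Grothendieck group is the Mukai lattice $\N(X)=\Z\oplus\NS(X)\oplus\Z$, of signature $(2,\rho)$. Put
\[R(X)=\{\delta\in\N(X):\delta^2=-2\}\cup\{v\in\N(X)\tensor\R: v\neq 0,\ v^2\geq 0\}.\]
A vector $\mho\in\N(X)\tensor\C$ is orthogonal to no element of $R(X)$ exactly when its real and imaginary parts span a positive definite plane which is orthogonal to no $(-2)$-class. These vectors form an open set with two components. Bridgeland's period domain $\P_0^+(X)$ is the one containing $\exp(i\omega)$ for large ample classes $\omega$.

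Throughout the paper, $\Stab$ denotes a space of stability conditions with the support property (see Section \ref{stab}). The Mukai pairing identifies central charges with vectors, which gives a map $\pi\colon\Stab(X)\to\N(X)\tensor\C$. Let $\Aut^0\D(X)$ be the group of autoequivalences which act trivially on cohomology. The following three results will be used.
\begin{itemize}
\item[(K1)] There is a component $\Stab^\dagger(X)$ which $\pi$ maps onto $\P_0^+(X)$ as a covering. Its stabiliser $\Gamma\subset\Aut^0\D(X)$ acts freely on it and is the group of deck transformations (Bridgeland \cite[Theorem 1.1]{B2}).
\item[(K2)] The group $\Aut^0\D(X)$ acts transitively on the components of $\Stab(X)$ (Ouchi \cite[Theorem 1.3]{Ou}).
\item[(K3)] If $\rho=1$ then $\Stab(X)$ is contractible (Bayer and Bridgeland \cite{BB}, together with \cite[Corollary 1.5]{Ou}).
\end{itemize}

\subsection{}
Now take smooth projective curves $C_1,\dots,C_n$ of genus at least one, and set
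\[X_n=X\times C_1\times\cdots\times C_n,\qquad \N_n=\N(X)\tensor(\Z^2)^{\tensor n}.\]
The $j$th copy of $\Z^2$ records rank and degree on $C_j$. Each object of $\D(X_n)$ has a class in $\N_n$, obtained from the K\"unneth components which involve only the even cohomology of the factors. We write $\Stab(X_n)$ for the space of stability conditions with respect to this lattice.

For $n\leq 1$ the lattice $\N_n$ is the whole numerical Grothendieck group, since $X$ has no odd cohomology. The same holds for all $n$ if the curves are very general, because monodromy then excludes Hodge classes involving any $H^1(C_j)$.

For $V_j\in\D(C_j)$ write $\zeta_j=\deg(V_j)-i\rk(V_j)$. Any homomorphism $Z\colon\N_n\to\C$ has the form
\begin{equation}\label{poly}
Z(F\boxtimes V_1\boxtimes\cdots\boxtimes V_n)=\sum_{I\subset\{1,\dots,n\}}(\mho_I,v(F))\prod_{j\in I}\bar\zeta_j\prod_{j\notin I}\zeta_j
\end{equation}
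for unique vectors $\mho_I\in\N(X)\tensor\C$. We identify $Z$ with the polynomial
\[\mho(z)=\sum_I\mho_I\prod_{j\in I}z_j,\]
which is \emph{multi-affine}, meaning of degree at most one in each variable. Thus $\pi$ maps $\Stab(X_n)$ to the vector space of multi-affine maps $\C^n\to\N(X)\tensor\C$. Let $\DD\subset\C$ be the closed unit disc, and define an open subset of this vector space by
\[\P_n^+(X)=\big\{\mho:\mho(z)\in\P_0^+(X)\text{ for all }z\in\DD^{\,n}\big\}.\]

\begin{thm}\label{main}
Let $X$ be a complex projective K3 surface, and let $C_1,\dots,C_n$ be smooth projective curves of genus at least one.
\begin{itemize}
\item[(a)] The space $\Stab(X_n)$ has a connected component $\Stab^\dagger(X_n)$ whose image under $\pi$ is $\P_n^+(X)$, and
\[\pi\colon\Stab^\dagger(X_n)\lra\P_n^+(X)\]
is a covering map. The autoequivalences $\Phi\boxtimes\operatorname{id}$ with $\Phi\in\Gamma$ act freely on this component and form the group of deck transformations.
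\item[(b)] Every connected component of $\Stab(X_n)$ is the image of $\Stab^\dagger(X_n)$ under $\Phi\boxtimes\operatorname{id}$ for some $\Phi\in\Aut^0\D(X)$.
\item[(c)] The space $\Stab(X_n)$ deformation retracts onto a copy of $\Stab(X)$. In particular it is contractible when $X$ has Picard number one.
\end{itemize}
\end{thm}

For example, the period domain of a threefold $X\times C$ consists of the pairs $(\mho_0,\mho_1)$ such that
\[\mho_0\in\P_0^+(X)\quad\text{and}\quad|(\mho_1,v)|<|(\mho_0,v)|\ \text{ for all }v\in R(X).\]

\subsection{}
The new ingredient in Theorem \ref{main} holds for any smooth complex projective variety $Y$ and any lattice $\Lambda$ of numerical invariants. Let $\Disc_n\Stab(Y)$ denote the space of continuous maps $\DD^{\,n}\to\Stab(Y)$ along which the central charge is multi-affine.

\begin{thm}\label{general}
Let $C_1,\dots,C_n$ be smooth projective curves of genus at least one. There is an isomorphism of complex manifolds
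\[\Stab(Y\times C_1\times\cdots\times C_n)\cong\Disc_n\Stab(Y)\]
which acts on central charges as in \eqref{poly}. The left-hand side is taken with respect to the lattice $\Lambda\tensor(\Z^2)^{\tensor n}$.
\end{thm}

For one curve this says that $\Stab(Y\times C)$ is the bundle of open unit balls in the tangent bundle of $\Stab(Y)$, for the norm introduced in \cite{B1}.

The proof starts from the stability conditions on $Y\times C$ constructed by Liu \cite{Liu}, using the t-structures of Abramovich and Polishchuk \cite{AP,Po}. We prove a support property for them with a constant depending only on the genus, and so obtain a map $\Stab(Y)\to\Stab(Y\times C)$ which is linear on central charges. The main point is that the existence of such a map already forces the optimal constant. Indeed, a tangent vector has norm less than one exactly when the affine disc which it defines can be lifted, and our map takes affine discs to affine discs. The norm is also unchanged by complex conjugation. Together these two facts produce every stability condition on $Y\times C$.

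Several ideas come from earlier work. Invariance under $\Pic^0$ is due to Polishchuk \cite{Po}. Its use to control stable factors, and the type of uniqueness argument given in Section \ref{fibre}, come from Fu, Li and Zhao \cite{FLZ} and from Li, Macr\`i, Perry, Stellari and Zhao \cite{LMPSZ}. The latter paper proves that a stability condition on a product of curves of positive genus is determined by its central charge and the phase of a point. The relation between pencils of central charges and monotonicity of phases is a theme of Li's paper \cite{Li}. Earlier descriptions of components in dimension three include those of Bayer, Macr\`i and Stellari \cite{BMS} for polarised abelian threefolds and related varieties, and of Haiden and Sung \cite{HS} for the cube of an elliptic curve.

\subsection{}
Theorem \ref{main} uses (K1)--(K3) and does not reprove them. It also does not decide whether $\Stab^\dagger(X_n)$ is simply-connected when $\rho>1$. By part (c), that question is equivalent to the corresponding part of \cite[Conjecture 1.2]{B2} for $X$. Fan, Lee and Li \cite{FLL} have reduced the contractibility of $\Stab^\dagger(X)$ to a convexity statement, and have announced a proof of that statement. Their result would make $\Stab^\dagger(X_n)$ contractible for all $X$ and $n$. It is not used here.

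\section{Stability conditions}\label{stab}

This section fixes notation. The basic definitions are those of \cite{B1}. All varieties are smooth and projective over $\C$, and all functors are derived.

Fix a variety $Y$, a free abelian group $\Lambda$ of finite rank, and a surjection $v\colon K(Y)\to\Lambda$ which factors through numerical equivalence. Choose a Euclidean norm on $\Lambda\tensor\R$. A stability condition $\tau=(Z,\P)$ with $Z\in\Hom(\Lambda,\C)$ has the \emph{support property} if $\|v(F)\|/|Z(F)|$ is bounded on semistable objects $F$. Equivalently, there is a quadratic form on $\Lambda\tensor\R$ which is negative definite on $\ker Z$ and non-negative on the classes of semistable objects.

Such stability conditions are locally finite. They form a complex manifold $\Stab(Y)$, and the central charge is a local isomorphism $\Stab(Y)\to\Hom(\Lambda,\C)$. We need the following effective form of this statement.

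\begin{thm}[{\cite[Proposition A.5]{BMS}, \cite[Theorem 1.2]{Ba}}]\label{deform}
Suppose that $\tau=(Z,\P)$ has the support property with respect to a quadratic form $Q$. Let $U$ be the component containing $Z$ of the set of central charges on whose kernel $Q$ is negative definite. Then the component containing $\tau$ of the preimage of $U$ is a covering space of $U$, and all its points have the support property with respect to $Q$.
\end{thm}

For $\tau=(Z,\P)\in\Stab(Y)$ and $W\in\Hom(\Lambda,\C)$ put
\[\|W\|_\tau=\sup\big\{|W(F)|/|Z(F)|: F\text{ is semistable in }\tau\big\}.\]
By Theorem \ref{deform} these norms, and the constant in the support property, are locally bounded as $\tau$ varies. Note that $\|\overline W\|_\tau=\|W\|_\tau$, where $\overline W(F)=\overline{W(F)}$.

As usual, $\phi^+(F)$ and $\phi^-(F)$ are the largest and smallest phases of the semistable factors $A_j$ of a nonzero object $F$, and $m(F)=\sum_j|Z(A_j)|$ is its mass. All three are continuous on $\Stab(Y)$.

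For $\theta\in\R$ let $H_\theta$ be the cohomology functor with values in the heart $\P((\theta,\theta+1])$, and define
\begin{gather*}
\ell_\theta(F)=\Im\big(e^{-i\pi\theta}Z(H_\theta F)\big)\geq 0,\\
m_\theta(F)=\sum_{k\in\Z}\ell_{\theta+k}(F)=\sum_j\big|\Im\big(e^{-i\pi\theta}Z(A_j)\big)\big|.
\end{gather*}
By the long exact sequence in cohomology, both functions are \emph{subadditive}: for a triangle $F'\to F\to F''$, the value on $F$ is at most the sum of the values on $F'$ and $F''$. Elementary trigonometry gives
\begin{equation}\label{twocuts}
m_\theta(F)\leq m(F)\leq 2\big(m_\theta(F)+m_{\theta+1/4}(F)\big).
\end{equation}
The functions $\ell_\theta$ determine the slicing, since $F\in\P(\phi)$ if and only if $\ell_\theta(F)=0$ for all $\theta\notin(\phi-1,\phi)$. When necessary, the stability condition is shown as a superscript.

\begin{lemma}\label{growth}
Let $\tau_t$, for $0\leq t\leq 1$, be a path in $\Stab(Y)$ with central charge $Z+tW$. If $\|W\|_{\tau_t}\leq K$ for all $t$, then $m^{\tau_1}(F)\leq e^Km^{\tau_0}(F)$ for all $F$.
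\end{lemma}

\begin{proof}
The function $f(t)=m^{\tau_t}(F)$ is continuous, hence bounded. By the support property, the list $(v_j)$ of classes of the semistable factors of $F$ takes only finitely many values along the path. Each list defines a semi-algebraic function $\sum_j|Z(v_j)+tW(v_j)|$. For all but finitely many $t$, the function $f$ therefore agrees near $t$ with the function defined by the list at $t$. At such points $f'(t)\leq\sum_j|W(v_j)|\leq Kf(t)$.
\end{proof}

\section{Affine discs}\label{discs}

The aim of this section is to recover the norms $\|\cdot\|_\tau$ from the local isomorphism $\Stab(Y)\to\Hom(\Lambda,\C)$ alone.

\begin{defn}
An \emph{affine disc} is a continuous map $z\mapsto\tau_z$ from $\DD$ to $\Stab(Y)$ such that $\tau_z$ has central charge $Z+zW$, for fixed $Z,W\in\Hom(\Lambda,\C)$.
\end{defn}

These are the points of $\Disc_1\Stab(Y)$. We give $\Disc_n\Stab(Y)$ the compact-open topology. If a map from $\DD^{\,n}$ to $\Hom(\Lambda,\C)$ has been lifted to $\Stab(Y)$, then by compactness every nearby map has a unique nearby lift. Hence $\Disc_n\Stab(Y)$ is a complex manifold, locally isomorphic to the vector space of multi-affine polynomials.

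\begin{lemma}\label{winding}
Let $(\tau_z)$ be an affine disc with central charge $Z+zW$. If $F$ is semistable in $\tau_1$ then $|W(F)|\leq|Z(F)|$.
\end{lemma}

\begin{proof}
For $t\in\R$ let $\phi_t^-$ denote the smallest phase with respect to $\tau_{\exp(2\pi it)}$. The function $f(t)=\phi^-_t(F)-t$ is continuous and satisfies $f(t-1)=f(t)+1$.

\Step1 Fix $t_0$, and take the triangle $A\to F\to B$ in which $B$ is the semistable factor of smallest phase at time $t_0$. For $t$ near $t_0$ put
\[\psi(t)=\tfrac1\pi\arg\big(Z(B)+e^{2\pi it}W(B)\big)-t,\]
with the branch chosen so that $\psi(t_0)=f(t_0)$. We claim that $f\leq\psi$ near $t_0$.

The triangle $F\to B\to A[1]$ gives $\phi_t^-(B)\geq\min\{\phi_t^-(F),\phi_t^-(A)+1\}$, where $\phi_t^-(0)=+\infty$. By continuity $\phi_t^-(A)+1>\phi_t^-(B)$ near $t_0$, so $\phi^-_t(F)\leq\phi^-_t(B)$. The phases of the factors of $B$ stay in a short interval, so $\phi_t^-(B)\leq\psi(t)+t$. This proves the claim.

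Differentiation gives
\[\psi'(t)=\frac{|W(B)|^2-|Z(B)|^2}{|Z(B)+e^{2\pi it}W(B)|^2}.\]
Thus $\psi$ is strictly increasing, constant, or strictly decreasing.

\Step2 Assume that $|W(F)|>|Z(F)|$. At $t_0=0$ we have $B=F$, so Step 1 shows that $f(t)<f(0)$ for small negative $t$. Since $f(-1)>f(0)$, the first point $t_0$ at which $f$ attains its minimum on $[-1,0]$ is an interior point. Apply Step 1 there. If $\psi$ is non-decreasing then $f(t)\leq f(t_0)$ for $t$ slightly less than $t_0$. Otherwise $f(t)<f(t_0)$ for $t$ slightly greater than $t_0$. Both conclusions contradict the choice of $t_0$.
\end{proof}

The following identity will twice be used to make an inequality strict. For $\eta\in\R$ put
\[Z^\eta=Z-\eta(Z+W),\qquad W^\eta=W+\eta(Z+W).\]
Then $Z^\eta+W^\eta=Z+W$ and
\begin{equation}\label{strict}
|Z^\eta|^2-|W^\eta|^2=|Z|^2-|W|^2-2\eta\,|Z+W|^2.
\end{equation}

\begin{prop}\label{disc}
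Take $Z,W\in\Hom(\Lambda,\C)$ and $w\in\DD$, and suppose that $\tau\in\Stab(Y)$ has central charge $Z+wW$. The following are equivalent.
\begin{itemize}
\item[(a)] There is an affine disc $(\tau_z)$ with central charge $Z+zW$ and $\tau_w=\tau$.
\item[(b)] There is an $\epsilon>0$ such that $|Z(F)|^2-|W(F)|^2\geq\epsilon\|v(F)\|^2$ for all objects $F$ which are semistable in $\tau$.
\end{itemize}
When $w=0$ they are also equivalent to $\|W\|_\tau<1$.
\end{prop}

\begin{proof}
The quadratic form $Q=|Z|^2-|W|^2-\epsilon\|\cdot\|^2$ is negative definite on $\ker(Z+zW)$ for all $z\in\DD$. By Theorem \ref{deform}, condition (b) implies (a), and implies moreover that (b) holds at every point of the disc.

For the converse it is therefore enough to prove (b) at $\tau_1$. For small $\eta>0$ there is a nearby affine disc with central charge $Z^\eta+zW^\eta$, and its value at $z=1$ is still $\tau_1$. Lemma \ref{winding} and \eqref{strict} show that
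\[|Z(F)|^2-|W(F)|^2\geq 2\eta\,|(Z+W)(F)|^2\]
whenever $F$ is semistable in $\tau_1$. The support property of $\tau_1$ now gives (b). The last assertion follows from the support property of $\tau$.
\end{proof}

\section{Restriction to a fibre}\label{fibre}

From now on $C$ is a curve of genus $g\geq1$. Let $p\colon Y\times C\to Y$ be the projection, and let $i_c\colon Y\to Y\times C$ be the inclusion of the fibre over $c\in C$. For $E\in\D(Y\times C)$ write $E_c=i_c^*E$. Pullbacks of sheaves from $C$ are left out of the notation.

Fix a line bundle $M$ of degree $g-1$ on $C$ with $H^*(C,M)=0$, and put
\[r(E)=v(E_c),\qquad d(E)=v\big(p_*(E\tensor M)\big).\]
These classes do not depend on $c$ or $M$. For a line bundle $L$ on $C$ one has $d(E\tensor L)=d(E)+\deg(L)\,r(E)$, and for a product $F\boxtimes V$ one has
\[r=\rk(V)\,v(F),\qquad d=\deg(V)\,v(F).\]
The space $\Stab(Y\times C)$ is defined using the map $(r,d)$ to $\Lambda\oplus\Lambda$. Iterating this definition gives the lattices of the introduction. Every central charge on $\Lambda\oplus\Lambda$ can be written uniquely as
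\begin{equation}\label{charge}
Z(d-ir)+W(d+ir),
\end{equation}
where $Z,W\in\Hom(\Lambda,\C)$ are extended $\C$-linearly.

\begin{defn}
A stability condition $\sigma$ on $Y\times C$ \emph{restricts} to a stability condition $\tau$ on $Y$ if $Z_\sigma\circ i_{c*}=Z_\tau$ and $i_{c*}\P_\tau(\phi)\subset\P_\sigma(\phi)$ for all $c\in C$ and $\phi\in\R$.
\end{defn}

In this case $i_{c*}$ preserves Harder--Narasimhan filtrations and masses, so $\tau$ is determined by $\sigma$. The support property is not assumed in the next three results.

\begin{lemma}\label{fibres}
Suppose that $\sigma$ restricts to $\tau$.
\begin{itemize}
\item[(a)] If $E\in\P_\sigma(\phi)$ then $E_c\in\P_\tau([\phi,\phi+1])$ for all $c\in C$.
\item[(b)] If $E_c\in\P_\tau([a,b])$ for all $c\in C$ then $E\in\P_\sigma([a-1,b])$.
\end{itemize}
\end{lemma}

\begin{proof}
Part (a) follows from the adjunctions
\[\Hom(E_c,F)=\Hom(E,i_{c*}F),\qquad\Hom(F,E_c[-1])=\Hom(i_{c*}F,E).\]

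For (b), take the triangle $A\to E\to B$ in which $A$ is the semistable factor of largest phase $\phi$, and suppose that $\phi>b$. By (a) the phases of $B_c[-1]$ are less than $\phi$. So are those of $E_c$, and hence those of $A_c$. By (a) again $A_c=0$ for all $c$, which is absurd.

Similarly, let $B$ be the factor of smallest phase $\phi$, and suppose that $\phi<a-1$. The phases of $E_c$ and $A_c[1]$ then exceed $\phi+1$, which forces $B_c=0$ for all $c$.
\end{proof}

\begin{lemma}\label{unique}
Two stability conditions on $Y\times C$ which have the same central charge and restrict to the same $\tau$ are equal.
\end{lemma}

\begin{proof}
Let $\P$ and $\Q$ be the two slicings. Lemma \ref{fibres} gives $\P(\phi)\subset\Q([\phi-1,\phi+1])$ for all $\phi$, and the same with $\P$ and $\Q$ exchanged. Take $E\in\P(\phi)$ and a triangle $A\to E\to B$ with
\[A\in\Q((\phi,\phi+1]),\qquad B\in\Q([\phi-1,\phi]).\]
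The $\P$-phases of $A$ exceed $\phi-1$. Those of $B[-1]$ and $E$ are at most $\phi$, so $A\in\P((\phi-1,\phi])$. If $A$ were nonzero, its central charge would lie in two disjoint half-planes. Hence $E\in\Q([\phi-1,\phi])$.

Now take instead $A\in\Q(\phi)$ and $B\in\Q([\phi-1,\phi))$. The $\P$-phases of $B$ are less than $\phi+1$, and those of $E$ and $A[1]$ are at least $\phi$. Thus $B\in\P([\phi,\phi+1))$, and $B=0$ for the same reason as before. So $\P(\phi)\subset\Q(\phi)$, and the result follows by symmetry.
\end{proof}

The next proof is where the positivity of the genus is needed.

\begin{prop}\label{restrict}
Let $\sigma$ be a locally finite stability condition on $Y\times C$, with central charge \eqref{charge}, which is invariant under tensoring by $\Pic^0(C)$. Then $\sigma$ restricts to a stability condition on $Y$ with central charge $Z+W$.
\end{prop}

\begin{proof}
\Step1 Let $E$ be supported set-theoretically on $Y\times\{c\}$. We show that the same holds for its stable factors.

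The group $\Pic^0(C)$ fixes $E$, so it permutes the finitely many isomorphism classes of stable factors. Being divisible, it fixes each of them. Let $H$ be a cohomology sheaf of a stable factor. If the support of $H$ dominated $C$, then a sufficiently ample twist of $H$ would push forward to a $\Pic^0(C)$-invariant sheaf of positive rank on $C$. Taking determinants shows that this is impossible when $g\geq1$.

So all the factors are supported on finitely many fibres. The category of objects with such support is the orthogonal direct sum of the categories attached to the individual fibres, and stable objects are indecomposable. The factors supported over a point $c'\neq c$ therefore give a Harder--Narasimhan filtration of the zero object, so there are none.

\Step2 Let $G$ be stable of phase $\phi$ and supported on $Y\times\{c\}$. Then $G(-c)\cong G$. The natural map $G(-c)\to G$ has nonzero cone $i_{c*}G_c$, so by stability it vanishes. Thus $i_{c*}G_c\cong G\oplus G[1]$. Put $G'=i_{c*}p_*G$. Since $p_*i_{c*}$ is the identity, applying $i_{c*}p_*$ gives
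\[G'\oplus G'[1]\cong G\oplus G[1].\]
The phases of both $G'$ and $G'[1]$ lie in $[\phi,\phi+1]$. Hence $G'\in\P_\sigma(\phi)$ and $G'\cong G$.

\Step3 Define $\P_c(\phi)=\{F\in\D(Y):i_{c*}F\in\P_\sigma(\phi)\}$. By Steps 1 and 2, the functor $p_*$ sends a semistable object of phase $\phi$ supported on $Y\times\{c\}$ into $\P_c(\phi)$, and preserves its central charge. Applying $p_*$ to the Harder--Narasimhan filtration of $i_{c*}F$ therefore gives one for $F$. The required vanishing of morphisms holds because $i_{c*}$ is faithful. So $\tau_c=(Z+W,\P_c)$ is a stability condition, and
\[\ell^\sigma_\theta(E)=\ell_\theta^{\tau_c}(p_*E)\]
for every $E$ supported on $Y\times\{c\}$.

\Step4 It remains to compare two points $c$ and $c'$. For $F\in\D(Y)$ and $k\geq1$, Step 3 gives $\ell^\sigma_\theta(F\boxtimes\OO_{kc})=k\,\ell_\theta^{\tau_c}(F)$. The triangle
\[F\boxtimes\OO_C\lra F\boxtimes\OO_C(kc)\lra F\boxtimes\OO_{kc}\]
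shows that this number differs from $\ell^\sigma_\theta(F\boxtimes\OO_C(kc))$ by an amount bounded independently of $k$. By invariance under $\Pic^0(C)$, the latter is unchanged when $c$ is replaced by $c'$. Letting $k\to\infty$ gives $\ell_\theta^{\tau_c}=\ell_\theta^{\tau_{c'}}$ for all $\theta$, so $\tau_c=\tau_{c'}$.
\end{proof}

Polishchuk proved that a numerical stability condition with the support property on a smooth projective variety is invariant under tensoring by $\Pic^0$; see \cite[Theorem 3.5.1 and Corollary 3.5.2]{Po} and \cite{FLZ}. Proposition \ref{restrict} therefore applies to all points of $\Stab(Y\times C)$. The functor $i_{c*}$ preserves phases and masses, so the restriction has the support property, and we obtain a continuous map
\[\res\colon\Stab(Y\times C)\lra\Stab(Y).\]

\begin{prop}\label{necessary}
If $\sigma\in\Stab(Y\times C)$ has central charge \eqref{charge}, then there is a unique affine disc $(\tau_z)$ with central charge $Z+zW$ and $\tau_1=\res(\sigma)$.
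\end{prop}

\begin{proof}
Let $F$ be semistable of phase $\phi$ in $\res(\sigma)$. By Lemma \ref{fibres}(b) the object $F\boxtimes\OO_C$ lies in $\P_\sigma([\phi-1,\phi])$. Its central charge is $-i(Z-W)(F)$, so
\[\Re\frac{(Z-W)(F)}{(Z+W)(F)}\geq0.\]
In other words $|Z(F)|\geq|W(F)|$.

Now deform $\sigma$ by replacing $(Z,W)$ with $(Z^\eta,W^\eta)$ for small $\eta>0$. The restriction varies continuously with constant central charge, so it does not change. Hence $|Z^\eta(F)|\geq|W^\eta(F)|$ as well. By \eqref{strict} and the support property, condition (b) of Proposition \ref{disc} holds with $w=1$. The disc is unique because a lift is determined by one of its values.
\end{proof}

\section{Constructing stability conditions}\label{construct}

In this section and the next, $\tau=(Z,\P)\in\Stab(Y)$ is \emph{rational}, meaning that $Z(\Lambda)\subset\QQ[i]$. Its heart $\A=\P((0,1])$ is then noetherian. By \cite[Theorem 2.6.1]{AP} and \cite[Theorem 3.3.6]{Po}, the category
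\[\A_C=\big\{E\in\D(Y\times C):p_*(E(kc))\in\A\text{ for }k\gg0\big\}\]
is the heart of a bounded t-structure, and it is preserved by tensoring with line bundles from $C$.

For $E\in\D(Y\times C)$ define real numbers by
\[Z(d(E))=a_0+ib_0,\qquad Z(r(E))=a_1+ib_1.\]
One has $b_1\geq0$ on $\A_C$. Define a slope on $\A_C$ by $\nu=(b_0-a_1)/b_1$, with $\nu=+\infty$ when $b_1=0$. Let $\T$ consist of the objects whose nonzero quotients all have $\nu>0$, and $\F$ of those whose nonzero subobjects all have $\nu\leq0$.

\begin{thm}[{Liu \cite[Section 3]{Liu}}]\label{liu}
The pair $(\T,\F)$ is a torsion pair in $\A_C$. For every rational $s>0$, the function
\[(sa_0+b_1)+i(b_0-a_1)\]
is a stability function with the Harder--Narasimhan property on the tilted heart $\B=\langle\F[1],\T\rangle$.
\end{thm}

This is Liu's construction with his second parameter equal to one, conjugated by the autoequivalence $-\tensor M$. Write $\sigma(\tau)$ for the stability condition with $s=1$. Its central charge is $Z(d-ir)$.

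\begin{lemma}\label{equivariant}
The stability condition $\sigma(\tau)$ restricts to $\tau$. If an element $\lambda$ of the group $\C$ acts on central charges as multiplication by an element of $\QQ[i]$, then $\sigma(\tau\cdot\lambda)=\sigma(\tau)\cdot\lambda$.
\end{lemma}

\begin{proof}
By construction $\sigma(\tau)$ is invariant under $\Pic^0(C)$. Its central charge has discrete image, so it is locally finite \cite[Lemma 4.4]{B2}. By Proposition \ref{restrict} it restricts to a stability condition with central charge $Z$. Since $i_{c*}\A\subset\T$, the heart of this restriction contains $\A$, and so equals $\A$. This proves the first statement. The second follows from Lemma \ref{unique}.
\end{proof}

\begin{lemma}\label{products}
Let $F$ be semistable of phase $\phi$ in $\tau$, and let $L$ be a line bundle on $C$. Then $F\boxtimes L$ is semistable of phase $\phi-\alpha$ in $\sigma(\tau)$, where $0<\alpha<1$ and $\cot(\pi\alpha)=\deg L$.
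\end{lemma}

\begin{proof}
\Step1 We show that a shift of $F\boxtimes L$ lies in $\B$. We may assume that $0<\phi\leq1$, so that $F\boxtimes L\in\A_C$. If $\phi=1$ then $b_1=0$ and $F\boxtimes L\in\T$. Suppose that $\phi<1$, and put $\mu=-\Re Z(F)/\Im Z(F)$. Then $\nu(F\boxtimes L)=\mu+\deg L$.

Let $G\subset F\boxtimes L$ be a nonzero subobject in $\A_C$, with invariants $a_j,b_j$. For $k\gg0$ the object $p_*(G\tensor M(kc))$ is a nonzero subobject in $\A$ of a direct sum of copies of $F$. Hence
\begin{equation}\label{sub}
b_0+kb_1>0,\qquad -(a_0+ka_1)\leq\mu(b_0+kb_1).
\end{equation}
Letting $k\to\infty$ gives $-a_1\leq\mu b_1$.

The functor $p_*$ has left adjoint $p^*$ and right adjoint $p^*(-)\tensor\omega_C[1]$, and $p^*$ is t-exact. So $p_*$ takes $\A_C$ to objects whose $\A$-cohomology lies in degrees $0$ and $1$. Now $G\tensor L^{-1}\tensor M$ is a subobject of $F\boxtimes M$, and $p_*(F\boxtimes M)=0$. It follows that $p_*(G\tensor L^{-1}\tensor M)\in\A[-1]$, and therefore $b_0\leq b_1\deg L$.

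Together with \eqref{sub}, this gives $b_1>0$ and $\nu(G)\leq\mu+\deg L$. Thus $F\boxtimes L$ lies in $\T$ if $\mu+\deg L>0$, and in $\F$ otherwise.

\Step2 Apply Step 1 to the stability conditions $\tau\cdot\lambda$ of Lemma \ref{equivariant}. For a dense set of real numbers $\theta$, a shift of $F\boxtimes L$ lies in $\P_{\sigma(\tau)}((\theta,\theta+1])$. No such $\theta$ can lie strictly between the smallest and largest phases of $F\boxtimes L$, so this object is semistable. Its phase lies in $[\phi-1,\phi]$ by Lemma \ref{fibres}(b), and its central charge is $(\deg L-i)Z(F)$. This determines the phase.
\end{proof}

\section{The support property}

We keep the rational stability condition $\tau=(Z,\P)$, and write $\sigma=\sigma(\tau)$ and $Z_\sigma=Z(d-ir)$. What matters in the following estimate is that the constant does not depend on $\tau$.

\begin{prop}\label{support}
There is a constant $K$, depending only on $g$, such that
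\[m^\tau(E_c)+m^\tau(p_*E)\leq K\,|Z_\sigma(E)|\]
for all $c\in C$ and all objects $E$ which are semistable in $\sigma$.
\end{prop}

\begin{proof}
The constants $K_1,K_2,\dots$ below depend at most on $g$. Write $Z_r(E)=Z(r(E))$.

\Step1 For any semistable object $E$, the ratio $w=Z_r(E)/Z_\sigma(E)$ satisfies
\begin{equation}\label{box}
|\Re w|\leq\tfrac12,\qquad 0\leq\Im w\leq1.
\end{equation}
Indeed, since $Z_\sigma(E)\in\QQ[i]$, Lemma \ref{equivariant} allows us to assume that $E$ has phase one. Then $E\in\B$ and $b_0=a_1$.

For $k\in\Z$ let $\tau'$ be the rational stability condition with heart $\A$ and central charge $Z+k\Im Z$. If an object $G$ has invariants $a_j,b_j$ with respect to $\tau$, then the invariants of $G(kc)$ with respect to $\tau'$ are
\begin{align*}
a_1'&=a_1+kb_1,& a_0'&=a_0+k(a_1+b_0)+k^2b_1,\\
b_1'&=b_1,& b_0'&=b_0+kb_1.
\end{align*}
In particular $\nu'(G(kc))=\nu(G)$ for $G\in\A_C$, so tensoring by $\OO_C(kc)$ takes $\B$ to the corresponding heart $\B'$. Apply Theorem \ref{liu} to $E(kc)\in\B'$. Since $b_0'=a_1'$, it gives
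\[s(a_0+2ka_1+k^2b_1)+b_1<0\]
for all rational $s>0$. Hence $b_1\leq0$ and $a_0+2ka_1+k^2b_1\leq0$. Taking $k=0,\pm1$ we find $a_0\leq0$ and $2|a_1|\leq-(a_0+b_1)$. As $w=(a_1+ib_1)/(a_0+b_1)$, this proves \eqref{box}.

\Step2 Next we bound the mass of $E_c$. For this step only, replace $\Lambda$ by its quotient $Z(\Lambda)\subset\QQ[i]$. The map $(Z_\sigma,Z_r)$ then embeds $(\Lambda\oplus\Lambda)\tensor\R$ in $\C^2$. By \eqref{box}, the quadratic form
\[Q=|Z_\sigma|^2-2|Z_r|^2+2\Im\big(Z_r\overline{Z_\sigma}\big)\]
is non-negative on semistable objects. For $0\leq t\leq1$, its restriction to the subspace $Z_\sigma=tZ_r$ of $\C^2$ is $(t^2-2)|Z_r|^2$, which is negative definite.

Theorem \ref{deform} gives a path $\sigma_t$, starting at $\sigma$, with central charge $Z_\sigma-tZ_r$. The form $Q$ is non-negative on the semistable objects of each $\sigma_t$. By compactness of the unit sphere in $\C^2$, there is an absolute constant $K_1$ such that $|Z_r|\leq K_1|Z_\sigma-tZ_r|$ whenever $Q\geq0$ and $0\leq t\leq1$. Lemma \ref{growth} therefore gives $m^{\sigma_1}\leq e^{K_1}m^\sigma$.

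The restrictions $\res(\sigma_t)$ have constant central charge, so they all equal $\tau$. The image of $\sigma$ under $-\tensor\OO_C(c)$ also restricts to $\tau$, and it has the same central charge as $\sigma_1$. By Lemma \ref{unique} it equals $\sigma_1$. Hence $m^\sigma(E(-c))\leq e^{K_1}m^\sigma(E)$. Now apply subadditivity and \eqref{twocuts} to the triangle $E(-c)\to E\to i_{c*}E_c$. For semistable $E$ the result is
\begin{equation}\label{fibremass}
m^\tau(E_c)\leq K_2|Z_\sigma(E)|.
\end{equation}

\Step3 Let $E$ be semistable of phase $\phi$. Let $L$ be $\OO_C$ or $\OO_C(c)$, so that the number $\alpha$ of Lemma \ref{products} is $\frac12$ or $\frac14$ respectively. Put
\[\theta=\phi+\alpha,\qquad G=p_*(E\tensor L^{-1}),\qquad G'=p_*(E\tensor L^{-1}\tensor\omega_C).\]
For $F\in\D(Y)$ one has
\[\Hom(F,G)=\Hom(F\boxtimes L,E),\qquad\Hom(G',F)=\Hom(E,F\boxtimes L[1]).\]
By Lemma \ref{products}, the phases of $G$ in $\tau$ are therefore at most $\theta$, and those of $G'$ are at least $\theta-1$.

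A nonzero section of $\omega_C$ gives a triangle $G\to G'\to N$, where $N$ is an iterated extension of $2g-2$ fibres of $E$. By \eqref{fibremass} we have $m_\theta(N)\leq K_3|Z_\sigma(E)|$. Now $\ell_{\theta+k}(G)=0$ for $k\geq0$, and subadditivity gives $\ell_{\theta+k}(G)\leq\ell_{\theta+k+1}(N)$ for $k\leq-2$. The remaining term $\ell_{\theta-1}(G)$ is controlled by the identity
\[\sum_k(-1)^k\ell_{\theta+k}(G)=\Im\big(e^{-i\pi\theta}Z(G)\big).\]
It follows that $m_\theta(G)\leq|Z(G)|+2m_\theta(N)$. Moreover
\[Z(G)=Z_\sigma(E)+(i+1-g-\deg L)\,Z_r(E),\]
so \eqref{box} gives $m_\theta(G)\leq K_4|Z_\sigma(E)|$.

We have now bounded $m_{\phi+1/2}(p_*E)$ and $m_{\phi+1/4}(p_*(E(-c)))$. The triangle $p_*(E(-c))\to p_*E\to E_c$ and \eqref{fibremass} bound $m_{\phi+1/4}(p_*E)$ as well. Finally \eqref{twocuts} bounds $m^\tau(p_*E)$.
\end{proof}

Any $U\in\Hom(\Lambda,\C)$ satisfies $|U(F)|\leq\|U\|_\tau\,m^\tau(F)$ for all $F\in\D(Y)$. Also $r(E)=v(E_c)$ and $d(E)=v(p_*E)+(g-1)r(E)$. This gives the following consequence.

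\begin{cor}\label{uniform}
For rational $\tau$ one has $\sigma(\tau)\in\Stab(Y\times C)$. There is a constant $K'$, depending only on $g$, such that
\[\|U(d-ir)\|_{\sigma(\tau)}\leq K'\|U\|_\tau\]
for all $U\in\Hom(\Lambda,\C)$.\qed
\end{cor}

\section{Proof of the main theorem}

The first step is to remove the rationality assumption.

\begin{prop}\label{section}
For every $\tau=(Z,\P)\in\Stab(Y)$ there is a unique $\sigma(\tau)\in\Stab(Y\times C)$ which has central charge $Z(d-ir)$ and restricts to $\tau$. It depends continuously on $\tau$.
\end{prop}

\begin{proof}
Let $S\subset\Stab(Y\times C)$ be the submanifold on which $W=0$ in \eqref{charge}. Both $S$ and $\Stab(Y)$ map to $\Hom(\Lambda,\C)$ by local homeomorphisms, and $\res$ commutes with these maps. So $\res\colon S\to\Stab(Y)$ is a local homeomorphism. It is injective by Lemma \ref{unique}, and it remains to show that it is onto.

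Given $\tau$, choose a rational $\tau'$ in a small coordinate ball around it. Let $Z'$ be its central charge, and put $U=Z-Z'$. The norms are locally bounded, so we can arrange that $K'\|U\|_{\tau'}<1$. By Corollary \ref{uniform} and Proposition \ref{disc}, there is an affine disc $(\sigma_z)$ with centre $\sigma(\tau')$ and central charge $(Z'+zU)(d-ir)$. It lies in $S$. For $0\leq t\leq 1$, the path $\res(\sigma_t)$ starts at $\tau'$ and lifts the segment from $Z'$ to $Z$. Hence $\res(\sigma_1)=\tau$.
\end{proof}

\begin{prop}\label{sufficient}
Let $(\tau_z)$ be an affine disc in $\Stab(Y)$ with central charge $Z+zW$. Then there is a point of $\Stab(Y\times C)$ which has central charge \eqref{charge} and restricts to $\tau_1$.
\end{prop}

\begin{proof}
Proposition \ref{disc} gives $\|\overline W\|_{\tau_0}=\|W\|_{\tau_0}<1$. By the same proposition there is a second affine disc $(\tau'_z)$, with centre $\tau_0$ and central charge $Z+z\overline W$. By Proposition \ref{section}, the map $z\mapsto\sigma(\tau'_z)$ is an affine disc in $\Stab(Y\times C)$, with central charge
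\[Z(d-ir)+z\,\overline W(d-ir).\]
Applying Proposition \ref{disc} on $Y\times C$, we find $\|\overline W(d-ir)\|_{\sigma(\tau_0)}<1$.

The complex conjugate of the function $\overline W(d)-i\overline W(r)$ is $W(d)+iW(r)$. Therefore $\|W(d+ir)\|_{\sigma(\tau_0)}<1$, and there is an affine disc $(\sigma_z)$ with centre $\sigma(\tau_0)$ and central charge
\[Z(d-ir)+z\,W(d+ir).\]
Its restriction has centre $\tau_0$ and central charge $Z+zW$, so $\res(\sigma_z)=\tau_z$. Thus $\sigma_1$ is the required point.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Proposition \ref{necessary} defines a map
\[\Stab(Y\times C)\lra\Disc_1\Stab(Y).\]
It is injective by Lemma \ref{unique} and surjective by Proposition \ref{sufficient}. It is continuous because $\res$ is continuous and a disc depends continuously on $\tau_1$ and $(Z,W)$. The pair $(Z,W)$ gives local coordinates on both sides, so the map is an isomorphism of complex manifolds. For $F\boxtimes V$ the central charge \eqref{charge} equals $\zeta Z(F)+\bar\zeta W(F)$, where $\zeta=\deg V-i\rk V$. This agrees with \eqref{poly}, and proves the case $n=1$.

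In general, put $Y_n=Y\times C_1\times\cdots\times C_n$, and apply the case of one curve to $Y_{n-1}\times C_n$. By induction,
\[\Stab(Y_n)\cong\Disc_1\Stab(Y_{n-1})\cong\Disc_1\big(\Disc_{n-1}\Stab(Y)\big).\]
A point of the last space is a continuous map $\DD^{\,n-1}\times\DD\to\Stab(Y)$ with central charge $Z(z')+z_nW(z')$, where $Z$ and $W$ are multi-affine in $z'=(z_1,\dots,z_{n-1})$. This is the same thing as a point of $\Disc_n\Stab(Y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Identify $\Stab(X_n)$ with $\Disc_n\Stab(X)$. An autoequivalence $\Phi$ of $\D(X)$ has a Fourier--Mukai kernel \cite{Or}, and so defines an autoequivalence $\Phi\boxtimes\operatorname{id}$ of $\D(X_n)$. At each stage of the induction this functor commutes with $i_{c*}$, $i_c^*$, $p_*$ and tensoring by $M$. The identification is therefore equivariant.

The homotopy which replaces a polydisc $\gamma(z)$ by $\gamma(sz)$, for $0\leq s\leq1$, retracts $\Disc_n\Stab(X)$ onto the constant polydiscs. These form a copy of $\Stab(X)$. Together with (K3), this proves (c). It also shows that the components of $\Stab(X_n)$ are the spaces of polydiscs in the components of $\Stab(X)$. Define $\Stab^\dagger(X_n)$ to be the one corresponding to $\Stab^\dagger(X)$. Then (b) follows from (K2).

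By (K1), a polydisc in $\Stab^\dagger(X)$ projects to a point of $\P_n^+(X)$. Conversely, $\DD^{\,n}$ is simply-connected, so each $\mho\in\P_n^+(X)$ has exactly one lift through each point above $\mho(0)$. Thus
\[\Stab^\dagger(X_n)=\P_n^+(X)\times_{\P_0^+(X)}\Stab^\dagger(X)\]
is the pullback of Bridgeland's covering along the map $\mho\mapsto\mho(0)$. It is a connected covering of $\P_n^+(X)$, and $\Gamma$ acts freely and transitively on its fibres. Hence $\Gamma$ is the group of deck transformations, which proves (a).
\end{proof}

The theorem has a numerical consequence which takes the place of the inequality $v^2\geq-2$: a linear estimate holds for all semistable objects as soon as it holds for product classes.

\begin{cor}\label{bg}
Take $\sigma\in\Stab(X_n)$ and $U\in\Hom(\N_n,\C)$. Suppose that $|U(\xi)|<|Z_\sigma(\xi)|$ for all $\xi=v\tensor e_1\tensor\cdots\tensor e_n$ with $v\in R(X)$ and $0\neq e_j\in\R^2$. Then $\|U\|_\sigma<1$.
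\end{cor}

\begin{proof}
For $w\in\DD$ let $\mho_w$ be the polynomial corresponding to $Z_\sigma+wU$. Fix $v\in R(X)$. By \eqref{poly}, the function $(\mho_w(z),v)$ has no zero with $|z_1|=\dots=|z_n|=1$. When $w=0$ it has no zero on $\DD^{\,n}$. Applying the argument principle in one variable at a time shows that it has no zero on $\DD^{\,n}$ for any $w$. By continuity $\mho_w\in\P_n^+(X)$ for all $w$. Theorem \ref{main} lifts the map $w\mapsto\mho_w$ to an affine disc with centre $\sigma$, and Proposition \ref{disc} applies.
\end{proof}

\section{Calabi--Yau quotients}

Let a finite group $G$ act on a K3 surface $X$ and on an elliptic curve $C$, in such a way that the diagonal action on $X\times C$ is free. Let $u\colon X\times C\to T$ be the quotient map. The best-known example is the Enriques Calabi--Yau threefold, for which $G=\Z/2$ acts by an Enriques involution on $X$ and by $-1$ on $C$. Stability conditions on Calabi--Yau threefolds of this kind have been constructed by Dutta \cite{Du}. The results above give entire components.

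The fixed locus $\Stab^\dagger(X)^G$ is not empty, since it contains the geometric stability conditions with central charge $\exp(i\omega)$ for large invariant ample classes $\omega$. Let $\Sigma$ be one of its components. The fixed locus is open and closed in the preimage of $\P_0^+(X)^G$, so $\Sigma$ covers a component $\P_G$ of $\P_0^+(X)^G$. Define $\Stab(T)$ using the whole numerical Grothendieck group $\N(T)$.

\begin{cor}
The space of affine discs in $\Sigma$ is isomorphic to a connected component of $\Stab(T)$. This component is a covering space of
\[\big\{(\mho_0,\mho_1):\mho_0+z\mho_1\in\P_G\text{ for all }z\in\DD\big\}.\]
\end{cor}

\begin{proof}
An automorphism of $C$ changes neither the central charge nor the restriction of a point of $\Stab(X\times C)$, so it acts trivially by Lemma \ref{unique}. Theorem \ref{general} therefore identifies $\Stab(X\times C)^G$ with the space of affine discs in $\Stab(X)^G$.

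By \cite[Theorem 1.1]{MMS}, a $G$-invariant stability condition induces one on $T$, in which an object $E$ is semistable precisely when $u^*E$ is, and the resulting map is a closed embedding. Now $u^*$ identifies $\N(T)\tensor\QQ$ with the $G$-invariant part of $\N_1\tensor\QQ$. So the induced stability conditions have the support property, and the embedding is a local isomorphism. Its image is thus a union of components of $\Stab(T)$. The covering property follows by lifting discs, as in the proof of Theorem \ref{main}.
\end{proof}

\section{Final remarks}

The assumption on the genus cannot be removed from Theorem \ref{general}. If $Y$ is a point then $\Disc_1\Stab(Y)$ is the product of $\C$ with an open disc, whereas $\Stab(\mathbb P^1)\cong\C^2$ by a theorem of Okada \cite{Ok}.

When $n\geq2$ and the curves are special, for instance when two of them are isogenous elliptic curves, $\N_n$ is a proper quotient of the numerical Grothendieck group of $X_n$. Theorem \ref{main} still holds in that case, but it says nothing about central charges which involve the additional algebraic classes. Describing those, and treating the product of two K3 surfaces, are problems which the present method does not solve.

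\end{document}
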